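\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=cyan,linkcolor=blue]{hyperref}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{Sharp volume bounds for drilling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the largest volume gain produced by drilling a simple closed geodesic of length at most $\ell$, over all closed orientable hyperbolic 3-manifolds, is comparable to $e^{\ell/3}-1$.
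\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed hyperbolic 3-manifold and let $\gamma$ be a simple closed geodesic of length $\ell$. The complement $M-\gamma$ is again hyperbolic, and it has larger volume. Bridgeman \cite{Bri} proved for a family of examples that the gain is at most $\pi\ell$, and conjectured that this always holds. Agol \cite{A1} found numerical evidence against the constant $\pi$ and asked how large the gain can really be. We determine the answer as a function of $\ell$, up to a universal factor. All manifolds in this paper are orientable.

\subsection*{The upper bound}
The length alone controls the gain.

\begin{thmA}\label{thm:upper}
There is a universal constant $c>0$ such that every simple closed geodesic $\gamma$ of length $\ell$ in a closed hyperbolic 3-manifold $M$ satisfies
\[
\vol(M-\gamma)\le\vol(M)+c\,(e^{\ell/3}-1).
\]
\end{thmA}

Earlier estimates need more information. Hodgson and Kerckhoff \cite{HK} treat short geodesics. When $\gamma$ has an embedded tube of radius $R$, Agol \cite{A1} and Agol, Storm, Thurston and Dunfield \cite{AST} bound $\vol(M-\gamma)$ by a multiple of $\vol(M)$, with a factor that blows up as $R\to0$. Viaggi \cite{V} recently bounded the gain by $c\ell/R$ for $R<1$. Theorem \ref{thm:upper} keeps this additive form and makes no assumption on $R$. We know of no earlier bound that depends only on $\ell$.

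\subsection*{The lower bound}
Both the exponential and its rate are necessary, even among manifolds of bounded volume.

\begin{thmA}\label{thm:lower}
There are a constant $c>0$ and, for every large integer $n$, a closed hyperbolic 3-manifold $M_n$ with a simple closed geodesic $\gamma_n$ such that
\[
\vol(M_n)\le c,\qquad |\ell(\gamma_n)-2\log n|\le c,\qquad \vol(M_n-\gamma_n)\ge n^{2/3}/c.
\]
\end{thmA}

\begin{corA}\label{cor:sharp}
Let $\Delta(\ell)$ be the supremum of $\vol(M-\gamma)-\vol(M)$ over all closed hyperbolic 3-manifolds $M$ and all simple closed geodesics $\gamma\subset M$ of length at most $\ell$. There is a constant $c>0$ such that, for all $\ell>0$,
\[
c^{-1}(e^{\ell/3}-1)\le\Delta(\ell)\le c\,(e^{\ell/3}-1).
\]
\end{corA}

So Bridgeman's conjecture remains false if $\pi\ell$ is replaced by any polynomial in $\ell$, even one whose coefficients depend on an upper bound for $\vol(M)$. It matters here that $M$ varies. The exponential growth comes from deep Margulis tubes, and a lower bound on the systole of $M$ makes the gain at most polynomial (Remark \ref{rem:extra}). We do not determine the best constants.

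\subsection*{On the proofs}
The exponent has a simple origin. A geodesic can dive close to the core of a tube of radius $\log n$ and come back at a cost of $2\log n$ in length. It meets each level torus of the tube in two points. Their difference traces a convex curve in the plane, which we call the track, and the track is about $n$ lattice steps long. Pulled tight against the lattice it becomes a convex polygon. Since Jarn\'ik \cite{Ja} it has been known that such a polygon has at most about $n^{2/3}$ corners. We show, in effect, that each corner is worth a definite amount of volume and that nothing else contributes as much.

For Theorem \ref{thm:upper} we triangulate a region containing $\gamma$ and leave the hyperbolic metric alone elsewhere. We then convert the triangulation into a metric and apply Perelman's work through the integral of scalar curvature. This way of obtaining an additive error is due to Viaggi \cite{V}, following \cite{AST}. Along the track we combine Jarn\'ik's Farey dissection with the idea of drilling a path of pants decompositions, due to Agol \cite{A2} and Brock \cite{Bro}.

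For Theorem \ref{thm:lower} we show that the track forces a distance of order $n^{2/3}$ in the curve graph of the twice-punctured torus. We turn distance into volume by counting short curves in a sweepout, as in work of Brock \cite{Bro} and Brock--Souto (see \cite{Sou}). A holomorphic perturbation makes the geodesics simple.

\section{Preliminaries}

We write $x\lesssim y$ if $x\le cy$ for a universal constant $c$, and $x\asymp y$ if also $y\lesssim x$. The symbol $\poly(\ell)$ denotes a quantity that is $\lesssim(1+\ell)^c$.

\subsection{Two volume inequalities}
For a compact 3-manifold $X$ with empty or toral boundary, or for its interior, let $\cV(X)$ be the total volume of the hyperbolic pieces of $X$. This is a fixed multiple of the simplicial volume. It is additive under connected sums and under gluing along incompressible tori, so it doubles when $X$ is doubled along boundary tori. It does not decrease when a link is removed. See \cite[Chapter 6]{Th} and \cite{Som}.

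For a Riemannian metric $g$ with scalar curvature ${\rm scal}_g$, put
\[
\cI(g)=\int\big(|{\rm scal}_g|/6\big)^{3/2}\,{\rm dvol}_g .
\]
For a hyperbolic metric this is the volume.

\begin{pro}\label{pro:scalar}
If $g$ is a complete metric on $X$ that is a union of hyperbolic cusps outside a compact set, then $\cV(X)\le\cI(g)$.
\end{pro}

\begin{proof}
Suppose that $X$ is closed. By Perelman's work, every metric with scalar curvature at least $-6$ has volume at least $\cV(X)$; see \cite[Section 3]{AST} and \cite[Section 93]{KL}. Let $Y$ be the Yamabe constant of the conformal class of $g$. If $Y\ge0$, there is a metric of non-negative scalar curvature, and scaling gives $\cV(X)=0$. Otherwise the class contains a metric of scalar curvature $-6$ and volume $(|Y|/6)^{3/2}$. H\"older's inequality gives $|Y|\le6\,\cI(g)^{2/3}$, as in \cite[Proposition 2.2]{V}.

In general, cut each cusp along a torus of tiny area, make the metric a product near that torus, and double. The added error is arbitrarily small.
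\end{proof}

\begin{thm}[{\cite[Theorem 9.1]{AST}}]\label{thm:ast}
Let $N$ be a compact 3-manifold whose interior is hyperbolic of finite volume, and let $F\subset N$ be a properly embedded incompressible surface. Cut $N$ along $F$, and let $N'$ be the double of the result along the copies of $F$. Then $\vol(N)\ge\frac12\cV(N')$.
\end{thm}

\subsection{Bounded geometry}
A Riemannian manifold has \emph{bounded geometry} if there are universal upper bounds for its curvature, the second fundamental form of its boundary and their derivatives, and universal lower bounds for its injectivity radius and the width of a boundary collar. A smooth triangulation is \emph{bounded} if the characteristic maps of its simplices and their inverses have universally bounded derivatives.

A compact manifold of bounded geometry has bounded triangulations of any fixed small mesh. The number of simplices is comparable to the volume, and on the boundary one may prescribe a subdivision of a given bounded triangulation. This is the classical triangulation procedure carried out in uniform charts; see \cite[Chapter II]{Mu}, \cite{CMS} and \cite{Bo}.

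\subsection{Geodesics in tubes}\label{sec:tubes}
A tube $T$ of radius $R$ around a closed geodesic has metric
\[
dr^2+\cosh^2r\,dz^2+\sinh^2r\,d\theta^2 .
\]
The coordinate $z+i\theta$ identifies each level $\{r={\rm const}\}$ with $\C/\Lambda$, where $\Lambda$ is generated by $2\pi i$ and the complex length of the core.

Fix two positive functions on $\R$ that equal $\cosh r$ and $\sinh r$ for $r\ge1$, and that both equal $e^r$ for $r\le0$. Using them in the formula above removes the core and replaces it with a cusp. We call this \emph{opening the core}. If $R\ge2$ and the core has length $\lambda$, it increases $\cI$ by $\lesssim\lambda$, because $\C/\Lambda$ has area $2\pi\lambda$. The new metric is still invariant under translations of $\C$.

A geodesic arc $\sigma\subset T$ with endpoints on $\partial T$ is \emph{generic} if its lift is not coplanar with the axis and does not lie in a plane orthogonal to the axis. Let $d>0$ be its distance from the axis.

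\begin{lem}\label{lem:track}
Let $\sigma$ be generic of length $2t$. After a translation of coordinates, $\sigma$ meets each level $r\in(d,R]$ in two points $\pm w(r)$. Call $x(r)=2w(r)\in\C$ the \emph{track} of $\sigma$.
\begin{enumerate}
\item Up to reflections in the axes, the track is the graph of the strictly concave function $h_\kappa(z)=2\arctan(\kappa\tanh(z/2))$ over an interval $(0,z_0]$, for some $\kappa>0$.
\item The length of the track in the flat metric of $\partial T$ is $\lesssim e^t$.
\item The arc $\sigma$ is embedded if and only if the track avoids $\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Parametrize $\sigma$ by arclength $s\in[-t,t]$ from its point closest to the axis. In the hyperboloid model, up to reflections, there is $\alpha\in(0,\pi/2)$ with
\begin{align*}
\cosh r\cosh z&=\cosh d\cosh s,&\cosh r\sinh z&=\cos\alpha\sinh s,\\
\sinh r\cos\theta&=\sinh d\cosh s,&\sinh r\sin\theta&=\sin\alpha\sinh s.
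\end{align*}
So $r$ is even and increasing in $|s|$, while $z$ and $\theta$ are odd and increasing, with $|\theta|<\pi/2$. Also $\tan\theta=\kappa\tanh z$ with $\kappa=\tan\alpha\coth d$. This gives (1) and (3). At $s=t$ the right column gives $z\cosh R\le\sinh t$ and $\theta\sinh R\le\frac\pi2\sinh t$. With monotonicity, this gives (2).
\end{proof}

\section{From triangulations to metrics}

This section shows that replacing a region by a triangulated one costs a bounded amount of volume per tetrahedron. It also shows how to triangulate around many arcs, however close they are to each other.

\begin{pro}\label{pro:surgery}
Let $(Z,g)$ be a complete Riemannian 3-manifold with compact boundary $\Sigma$, which is a union of hyperbolic cusps outside a compact set. Assume that $Z$ has bounded geometry near $\Sigma$, and let $\tau$ be a bounded triangulation of $\Sigma$. Let $Y$ be a compact 3-manifold bounded by $\Sigma$ and some tori, with a triangulation that extends $\tau$ and has $N$ tetrahedra. Then
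\[
\cV(Z\cup_\Sigma Y)\le\cI(g)+cN .
\]
\end{pro}

\begin{proof}
We remove the singularities of a piecewise flat metric by doubling and drilling (compare \cite{CT}). Cone each of the tori to a point, and make all the tetrahedra of the resulting complex $\widehat Y$ regular with unit edges. Attach a collar $\Sigma\times[0,1]$ made of right prisms.

Near a vertex of $\widehat Y$ the metric is $ds^2+s^2g_{\rm link}$. Replace the factor $s^2$ by a fixed positive function that equals $s^2$ near $s=1/4$ and is constant near $s=1/10$. Remove $\{s<1/10\}$, and double along the vertex links. The result is smooth away from the doubled edges.

An edge of $\widehat Y$ doubles to a circle. Near this circle the metric is $g_0+f^2d\varphi^2$ with $\varphi\in\R/\vartheta\Z$, where $\vartheta$ is the total dihedral angle. The metric $g_0$ and the function $f$ live on an annulus and are the same for all edges. Change them once and for all so that the circle is replaced by a hyperbolic cusp. The curvature of the new metric does not depend on $\vartheta$, and its volume is proportional to $\vartheta$. The sum of the angles $\vartheta$ is $\lesssim N$.

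The vertical edges of the collar have only boundedly many possible cone angles, since $\tau$ is bounded. We smooth them with fixed rotationally symmetric models. We now have a smooth metric of bounded curvature and volume $\lesssim N$. It is a product near each of the two copies of $\Sigma$, where it induces a standard smoothing $h$ of the equilateral metric of $\tau$.

The identification of $(\Sigma,h)$ with $(\Sigma,g)$ is piecewise smooth with uniform bounds. Its local pictures near vertices and edges form a precompact family, so we can round it to a diffeomorphism with bounded derivatives. Attach a copy of $Z$ to each copy of $\Sigma$, interpolating between the metrics in a collar. This adds $\lesssim{\rm area}(\Sigma)\lesssim N$ to $\cI$.

We obtain a manifold $X$ with a metric satisfying $\cI\le2\cI(g)+cN$. Topologically, $X$ arises from $Z\cup Y$ by removing balls, doubling along spheres and tori, and removing a link. So $\cV(X)\ge2\cV(Z\cup Y)$, and Proposition \ref{pro:scalar} applies.
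\end{proof}

Below, \emph{definable} refers to the o-minimal structure $\R_{\rm an,exp}$. The property we need is that the members of a definable family of sets have a bounded number of connected components \cite{DM}.

\begin{lem}\label{lem:tangle}
Fix a definable family of arcs in $\R^3$. Let $W$ be a 3-manifold built from $m$ tetrahedra and triangular prisms by affine gluings, with boundedly many cells around each edge. Let $\Gamma\subset W$ be a properly embedded 1-manifold, transverse to the 2-skeleton, that meets each cell in a union of at most $n$ arcs of the family.

After an isotopy fixing the 2-skeleton, $\Gamma$ is a subcomplex of a linear subdivision of $W$ with at most $m\poly(n)$ tetrahedra. Cells that do not touch a cell met by $\Gamma$ are only subdivided barycentrically.
\end{lem}

\begin{proof}
Work in one cell, with generic linear coordinates $(y_0,y_1,y_2)$. Cut the arcs into $O(n)$ graphs over intervals of the $y_0$-axis. For each pair of graphs, the differences of their $y_1$- and $y_2$-coordinates change sign, among $-,0,+$, a bounded number of times. So $O(n^2)$ points, including the ends of all the graphs, divide the axis into open intervals on which all these signs are constant. Divide each interval again at its midpoint.

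Over each resulting closed interval, any two graphs have a coordinate difference with a constant non-zero sign, except possibly at a common endpoint. Hence the straight-line homotopy from the graphs to their chords is an isotopy. It stays in the cell by convexity, and it makes $\Gamma$ polygonal with $O(n^3)$ segments there.

Cut the cell by two planes containing each segment and by a transverse plane through each endpoint. This gives $\poly(n)$ convex pieces. Take common refinements on shared faces and edges, and then subdivide barycentrically.
\end{proof}

\section{From tracks to triangulations}

Let $\sigma$ be an embedded generic arc in a tube $T$. In this section we choose a basis of $\Lambda$ and use it to identify the levels with $\R^2/\Z^2$.

Call a level $r$ \emph{irrational} if $x(r)$ lies on no line through two lattice points. By strict convexity of the track, all but countably many levels are irrational.

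\begin{pro}\label{pro:two strands}
Suppose that the track has length at most $L\ge1$ in these coordinates and that the level $\partial T$ is irrational. Let $\tau$ be a linear triangulation of $\partial T$ with $m$ triangles of bounded diameter, having the endpoints of $\sigma$ among its vertices.

Then there is a link $J\subset T-\sigma$ whose exterior has a triangulation with $\lesssim L^{2/3}+m^2$ tetrahedra that extends $\tau$ and contains $\sigma$ as a subcomplex.
\end{pro}

\begin{proof}
The two strands of $\sigma$ form a braid. So all the levels $r>d$, with their two marked points, are identified up to isotopy with one twice-marked torus $S$.

For a primitive $v\in\Z^2$ with $\det(v,x(r))\notin\Z$, let $P(v,r)$ be a pair of straight curves of direction $v$ that separates the two marked points at level $r$. It is a pants decomposition of $S$. Its isotopy class changes with $r$ only when $\det(v,x(r))$ crosses an integer, and the old and new pairs then intersect at most twice. If $|\det(v,v')|=1$, then $P(v,r)$ and $P(v',r)$ intersect at most four times. We call either change a \emph{move}.

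\smallskip
\emph{A short sequence of moves.} Let $q=\lceil L^{1/3}\rceil$. List the $\lesssim q^2$ primitive vectors of $[-q,q]^2$ in cyclic order as $v_1,v_2,\dots$. Consecutive vectors have determinant one and form an acute angle. One of them has length at least $q/2$, because their sum lies outside the square.

By convexity, the tangent of the track lies between $v_i$ and $v_{i+1}$ along a single subarc, say of length $L_i$. There $x'=\alpha v_i+\beta v_{i+1}$ with $\alpha,\beta\ge0$. Suppose that $|v_i|\ge q/2$; the other case is symmetric. Along the subarc $\det(v_{i+1},x)$ is monotone, with total variation
\[
\int\alpha\le L_i/|v_i|\le 2L_i/q .
\]
So we cross the subarc in $\lesssim1+L_i/q$ moves by using the direction $v_{i+1}$. At the end of the subarc, which we shift slightly to an irrational level, at most two moves change the direction to the next one needed. At the last level we go around the list to the direction $(1,0)$.

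This gives a sequence $P_0,\dots,P_k$ that starts at a level just above $d$, ends with $P((1,0),R)$, and has
\[
k\lesssim q^2+L/q\lesssim L^{2/3}.
\]

\smallskip
\emph{Blocks.} Fix a large constant $c_0$. A triangulation of $S$, with the marked points among its vertices, is \emph{adapted} to $P_i$ if it has at most $c_0$ triangles and its edges meet $P_i$ at most $c_0$ times. The Dehn twists along $P_i$ generate a subgroup of finite index in the stabilizer of $P_i$. So adapted triangulations fall into finitely many orbits under these twists. Choose one, $\tau_i$, for each $i$.

Consider the block $S\times[0,1]$ with $\tau_i$ on the bottom and $\tau_{i+1}$ on the top. Remove neighborhoods of $P_i\times\{1/3\}$ and $P_{i+1}\times\{2/3\}$. Twisting along the vertical annuli from these curves to the boundary shows that the block does not change when $\tau_i$ is twisted along $P_i$, or $\tau_{i+1}$ along $P_{i+1}$. Up to homeomorphism there are finitely many pairs $(P_i,P_{i+1})$. So there are finitely many blocks. Each has a triangulation of bounded size that extends $\tau_i$ and $\tau_{i+1}$ and contains the two vertical strands.

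Below the first level, remove the core of $T$. What remains is a thickened torus containing a trivial arc. The arc is parallel to a short segment that meets $P_0$ once. This configuration is unique up to homeomorphism, so for a suitable $\tau_0$ it too has a triangulation of bounded size.

Finally, we may take $\tau_k$ linear with triangles of bounded diameter. Its common refinement with $\tau$ has $\lesssim m^2$ cells, so a collar with $\lesssim m^2$ tetrahedra joins $\tau_k$ to $\tau$. Stack all these pieces.
\end{proof}

\section{From tracks to distance}

Let $\sigma$ again be an embedded generic arc in $T$, and let $S=\partial T-\sigma$. The \emph{curve graph} of $S$ has a vertex for each isotopy class of essential non-peripheral simple closed curves, and an edge for each disjoint pair. We write $d_S$ for its distance.

At a level just above $d$ the two marked points are very close. A straight meridian far from them bounds a meridian disk of $T$ disjoint from $\sigma$. Transporting it along the braid gives a curve $e\subset S$ that bounds such a disk.

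\begin{pro}\label{pro:distance}
Suppose that $\Lambda$ has covolume $\asymp n^{-2}$ and shortest vector of length $\asymp n^{-1}$. Suppose that the track is the graph of $h=h_\kappa$ over $(0,z_0]$, with $\kappa\asymp1$ and $z_0\ge3/4$. If $n$ is large, then every straight closed curve $a\subset S$ satisfies $d_S(e,a)\gtrsim n^{2/3}$.
\end{pro}

\begin{proof}
We find about $n^{2/3}$ segments that cross the track. We then show that a path from $e$ to $a$ must pass all of them, and can pass only two at a time. Set $\delta=n^{-2/3}$. On $[1/4,3/4]$ we have $|h'|\lesssim1$ and $-h''\asymp1$.

\smallskip
\emph{Good points.} For $z\in[1/3,2/3]$ define a norm on $\C=\R^2$ by
\[
\|(v_1,v_2)\|_z=\max\{\,|v_1|/\delta,\ |v_2-h'(z)v_1|/\delta^2\,\}.
\]
Its unit ball has area $4\delta^3$, which is comparable to the covolume of $\Lambda$. Fix a small $\eta>0$, and call $z$ \emph{good} if $\|v\|_z\ge\eta$ for all non-zero $v\in\Lambda$.

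If a non-zero $v\in\Lambda$ has $\|v\|_z<\eta$, then $|v|\lesssim\eta\delta$. Also $|v_1|\gtrsim|v|$, because $|v|\gtrsim n^{-1}\gg\delta^2$. So the set of $z$ spoiled by $v$ has measure $\lesssim\eta\delta^2/|v|$. There are $\lesssim n^2s^2$ non-zero lattice vectors of length at most $s$. Hence the bad set has measure
\[
\lesssim\sum_{0<|v|\lesssim\eta\delta}\frac{\eta\delta^2}{|v|}\lesssim\eta^2\delta^3n^2=\eta^2 .
\]
Choose $\eta$ so that the good set has measure at least $1/6$. By Minkowski's second theorem, at a good point $\Lambda$ has a basis of bounded $\|\cdot\|_z$-norm.

\smallskip
\emph{Gates.} Let $B_z(K)$ be the $\|\cdot\|_z$-ball of radius $K$ centered at $(z,h(z))$. By Taylor's formula, its points are at vertical distance $\lesssim(K+K^2)\delta^2$ from the graph of $h$.

If $z$ is good, there is a universal $K_1$ such that $B_z(K_1)$ contains a lattice point above the graph and one below it. The segment between them crosses the graph exactly once, by concavity. The crossing is not a lattice point, by Lemma \ref{lem:track}(3). Let the \emph{gate} at $z$ be the open subsegment between consecutive lattice points that contains the crossing.

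A \emph{strip} is a set $\{|\phi-k|<1\}$, where $k\in\Z$ and $\phi:\C\to\R$ is a real linear form with $\phi(\Lambda)=\Z$. Suppose that a strip meets the gate at $z$. One of the two vectors of the bounded basis has $|\phi|\ge1$. Moving along it, we see that the line $\{\phi=k\}$ meets $B_z(K_2)$ for a universal $K_2$.

Choose good points $z_1<\dots<z_m$ at mutual distance at least $K_3\delta$, with $m\gtrsim1/(K_3\delta)$. If a strip met three of their gates, an affine function would agree with $h$ up to $O(\delta^2)$ at three points that are $(K_3-2K_2)\delta$ apart. Since $-h''\asymp1$, this is impossible for a large universal $K_3$. So we have $m\gtrsim n^{2/3}$ gates, and each strip meets at most two.

\smallskip
\emph{Curves give strips.} This step uses the trees of Kent, Leininger and Schleimer \cite{KLS} in an elementary form. Translate each level so that its marked points are $0$ and $x(r)$. Let $\Omega=(\C-\Lambda)/\Lambda$, and lift the track to a path $\tilde x$ in the universal cover $\widetilde\Omega$. The surfaces $S_r=\Omega-\{x(r)\}$ are identified with $S$ by pushing the marked point along the track.

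Let $b\subset S_r$ be a non-separating curve, and let $\phi$ be a form as above that vanishes on its homology class. In $\Omega$, the curve $b$ is isotopic to the straight curve $\{\phi\equiv t \bmod 1\}$ for every $t\in(0,1)$. Lift such an isotopy to $\widetilde\Omega$. It carries the complementary region of the lifts of $b$ that contains $\tilde x(r)$ to a complementary region $U_t(b)$ of the lifts of the straight curve. Put $U(b)=\bigcup_tU_t(b)$.

The set $U(b)$ does not depend on $r$ or on the isotopies. It is connected, and its image in $\C$ lies in a strip. It contains $\tilde x(r)$ whenever $b$ is straight in $S_r$.

We claim that $U(b)\cap U(b')\ne\emptyset$ in each of two cases.
\begin{itemize}
\item The curves $b,b'$ are disjoint and distinct. Then they cobound an annulus in $\Omega$ containing $x(r)$. So $U_t(b)$ and $U_t(b')$ are adjacent regions, and the unions over $t$ overlap.
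\item Both are disjoint from one separating curve. That curve bounds a twice-punctured disk, so an arc from $x(r)$ to the puncture $0$ misses $b$ and $b'$. Then $U(b)$ and $U(b')$ both contain the end of its lift from $\tilde x(r)$.
\end{itemize}

Take a shortest path from $e$ to $a$ and delete its separating curves, no two of which are adjacent. The sets $U(b)$ of the remaining curves have connected union. This union contains $\tilde x(r)$ for $r$ close to $d$ and for $r=R$.

Each gate has a lift that $\tilde x$ crosses exactly once. That lift is a properly embedded line in $\widetilde\Omega$, so it separates these two points and meets some $U(b)$. Therefore $2(d_S(e,a)+1)\ge m$.
\end{proof}

\section{From distance to volume}

Let $H$ be the exterior of $\sigma$ in $T$. The arc $\sigma$ has a single minimum of $r$, so it is parallel into $\partial T$ and $H$ is a genus two handlebody. Write $\partial H=S\cup A$, where $A$ is the annulus around $\sigma$. Let $E$ be the disk bounded by $e$. Cutting $H$ along $E$ gives a solid torus in which the core of $A$ is a longitude.

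Let $\cD$ be the set of vertices of the curve graph that bound disks in $H$. For a curve $b\subset S$, let $D_b$ be the double of $H$ along the complement in $S$ of an annulus $A_b$ around $b$.

\begin{lem}\label{lem:handlebody}
\begin{enumerate}
\item Every curve of $\cD$ is at distance at most one from $e$.
\item If $d_S(b,\cD)\ge3$, then $(H,A\cup A_b)$ is an acylindrical pared manifold, and $D_b$ is hyperbolic of finite volume.
\item Suppose that $b$ and $b'$ are at distance at least $3$ from $\cD$ and are conjugate into a common cyclic subgroup of $\pi_1(H)$. Then $d_S(b,\cD)=d_S(b',\cD)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) This is known (see \cite{Sa}), and the proof is short. Suppose that a disk with boundary in $S$ meets $E$ minimally and non-trivially. Cut along $E$, leaving two copies $E^\pm$. An outermost subdisk, based on $E^+$ say, misses the longitude, so it is parallel into the boundary of the solid torus. By minimality its boundary arc encloses $E^-$. Then every arc of the boundary of the disk that leaves $E^-$ ends on $E^+$. So $E^+$ carries more endpoints than $E^-$, which is absurd.

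(2) The surface $S-A_b$ is incompressible, because $d_S(b,\cD)>1$ and the core of $A$ is non-trivial in $H$. Let $B$ be an incompressible annulus with boundary in $S-A_b$ that is not parallel into $\partial H$.

If both boundary curves of $B$ are peripheral in $S$, then $B$ can be made disjoint from $E$. It is then a longitudinal annulus in a solid torus, and is parallel into a neighborhood of $A$. So some boundary curve $b_1$ is non-peripheral. Make $B$ meet $E$ minimally. Either $E$ misses $B$, or surgery of $B$ along an outermost subdisk of $E$ gives an essential disk that misses $B$ and has boundary in $S$. In both cases $d_S(b_1,\cD)\le1$, so $d_S(b,\cD)\le2$, a contradiction.

Thus the pair is acylindrical, and Thurston's hyperbolization theorem applies to $D_b$.

(3) The curve $b$ is primitive in a cusp group of $D_b$, so it is not a proper power in $\pi_1(H)$. The same holds for $b'$. Hence $b$ and $b'$ are freely homotopic up to orientation, and the identity of $H$ is homotopic to a homotopy equivalence of pairs
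\[
(H,A\cup A_b)\to(H,A\cup A_{b'}).
\]
By Johannson's theorem, a homotopy equivalence of acylindrical pared manifolds is homotopic, as a map of pairs, to a homeomorphism (see \cite{Jo} and \cite[Section 2.11]{CM}). This homeomorphism preserves $S$ and $\cD$, and takes $b$ to $b'$.
\end{proof}

\begin{pro}\label{pro:volume}
If $d_S(e,a)$ is larger than a universal constant, then $D_a$ is hyperbolic and $\vol(D_a)\gtrsim d_S(e,a)$.
\end{pro}

\begin{proof}
By Lemma \ref{lem:handlebody}, $D_a$ is hyperbolic and $d_S(a,\cD)\ge d_S(e,a)-1$. Consider the inclusion of $S$ in $D_a$. The punctures and $a$ are parabolic, and $e$ is trivial.

\smallskip
\emph{A sweepout.} Take a compact core of $S$, with one vertex on each boundary circle and one interior vertex. Map the boundary circles to geodesic loops, and map the ends of $S$ by coning these loops to the cusp. Any triangulation of the core with these vertices gives a map of bounded area, by straightening its edges and triangles.

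Moving the interior vertex is a homotopy through such maps. A flip is also realized by a homotopy of bounded area: cone the quadrilateral from a point that moves from one diagonal to the other. Any two triangulations are connected by flips \cite{Ha}. So there is a homotopy $f_t:S\to D_a$, $t\in[0,1]$, through maps of bounded area, with the following ends. For $t=0$, the curve $e$ is an edge and is mapped to a point. For $t=1$, the curve $a$ is an edge and is mapped to a loop of length at most one, far out in its cusp.

Smooth the homotopy on the core and add a small metric to the pulled-back ones. We get a continuous family of metrics $h_t$ of bounded area for which $f_t$ is 1-Lipschitz. Prolong the family at its two ends by growing a flat cylinder of modulus one along $e$ and along $a$, respectively. The areas remain bounded.

Let $X_t$ be the finite area hyperbolic metric conformal to $h_t$. It varies continuously, and $e$ and $a$ have bounded hyperbolic length at the two ends of the family. Each $X_t$ has a simple closed geodesic of bounded length. By the collar lemma, any two such geodesics are at bounded distance in the curve graph, and each is the core of an annulus of definite modulus. By the length--area inequality, each is homotopic to a curve of bounded $h_t$-length.

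We obtain curves $e=b_0,b_1,\dots,b_k=a$ with $d_S(b_i,b_{i+1})\lesssim1$. Each is freely homotopic in $D_a$ to a loop of bounded length.

\smallskip
\emph{Counting.} The numbers $d_S(b_i,\cD)$ take $\gtrsim d_S(e,a)$ distinct values that are at least $3$. The corresponding curves are non-trivial in $\pi_1(H)$, by Dehn's lemma. Folding the double gives a retraction $\pi_1(D_a)\to\pi_1(H)$, and abelian subgroups of the free group $\pi_1(H)$ are cyclic. So by Lemma \ref{lem:handlebody}(3), curves with different values are not conjugate into a common abelian subgroup of $\pi_1(D_a)$.

On the other hand, the loops of bounded length in $D_a$ lie, up to conjugacy, in $\lesssim\vol(D_a)$ abelian subgroups. Indeed, the thin part has $\lesssim\vol(D_a)$ components, each with abelian fundamental group. The thick part is covered by $\lesssim\vol(D_a)$ balls of fixed radius, and each ball meets boundedly many classes of loops of bounded length.
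\end{proof}

\section{Proof of Theorem \ref{thm:upper}}

By the Margulis lemma there is a universal $\epsilon>0$ for which $M$ contains tubes with the following properties. Their radii are at least $2$, and their 3-neighborhoods are disjoint embedded tubes. The injectivity radius outside them is at least $\epsilon$. The shortest closed geodesic of each flat boundary torus has length in $[\epsilon,1]$. In particular, a tube of radius $R$ and core length $\lambda$ has $\lambda\cosh R\le1$.

If $\gamma$ is the core of one of these tubes, we open it, and Proposition \ref{pro:scalar} bounds the gain by $c\ell$. This case is contained in \cite{V}. Otherwise $\ell\ge\epsilon$, and it suffices to bound the gain by $ce^{\ell/3}$.

From now on we consider only the tubes that $\gamma$ enters. Each visit crosses a collar of width $3$, so $\gamma$ meets them in $\lesssim\ell$ arcs in total. We allow small isotopies of $\gamma$ to piecewise geodesic curves with $\lesssim\ell$ pieces and with corners outside the tubes. In this way we may assume that the arcs in the tubes are generic, and that $\gamma$ is transverse to the cell structures built below.

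\subsection*{Shortening the tori}
The boundary of a tube $T$ of radius $R$ may have very large area, so we cannot afford to triangulate it. We first split off the parts that are far from $\gamma$.

Choose a reduced basis $\mu_1,\mu_2$ for the flat torus $\partial T$, with $\mu_1$ shortest. It gives \emph{lattice coordinates} in $\R^2/\Z^2$ on all levels. Lengths in these coordinates are $\lesssim$ flat lengths on $\partial T$. Divide $\partial T$ into $\lceil|\mu_2|\rceil$ equal annuli parallel to $\mu_1$, which we call \emph{bands}. Their widths and circumferences are $\asymp1$.

Mark the bands that meet the radial projection of $\gamma\cap\{R\le r\le R+2\}$. Over all tubes, $\lesssim\ell$ bands are marked. A \emph{gap} is a maximal run of at least ten unmarked bands.

Open the core of $T$. For each gap, take the two circles that lie two bands in from its ends. Slit $\{r\le R+1\}$ along the radial annuli over these circles. Reglue the four sides crosswise, using the translation in the direction $\mu_2$ that takes one circle to the other. The region between the slits closes up and ends in a cusp of its own, and the two outer sides are joined to each other.

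Translations are isometries. So the volume is unchanged, and the metric is smooth except along one circle at level $R+1$, where the cone angle is $4\pi$. The local models near this circle form a precompact family. We smooth the metric in $\{|r-R-1|<1/2\}$, within one band of the circle, at a bounded cost in $\cI$.

The level $r=R$ now consists of one torus for each gap and a \emph{central torus}, in which every gap has been shortened to four bands. Remove everything below the central torus, and do the same in each tube. We get a Riemannian manifold $(Z,g)$, bounded by the central tori, with
\begin{equation}\label{eq:Z}
\cI(g)\le\vol(M)+c\ell,\qquad{\rm area}(\partial Z)\lesssim\ell .
\end{equation}

Identify each central torus with the original $\partial T$ by stretching the shortened gaps linearly in the direction $\mu_2$. Over a gap, the region $R\le r\le R+2$ of $M$ is a circle times a square. In $Z$ it has been replaced by a circle times a once-punctured square. So gluing the original tubes to $Z$ gives $M$ minus one circle for each gap. Nothing has changed near $\gamma$.

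\subsection*{The thick part}
The set $(\gamma\cap Z)\cup\partial Z$ is covered by $\lesssim\ell$ unit balls, and $Z$ has bounded geometry near it. So it has a neighborhood $U$ of bounded geometry and volume $\lesssim\ell$, whose frontier $\Sigma$ is at a definite distance from it.

Take a fine bounded triangulation of $U$ which on $\partial Z$ is a linear subdivision of the bands. It has $\lesssim\ell$ simplices.

We may assume that the simplices near $\gamma$ are parametrized by maps from a fixed definable family. Indeed, near $\gamma$ we have Klein charts and the charts $(r,z,\theta)$, with definable transition maps. Keep the affine simplices of $\partial Z$. By induction on dimension, replace each other characteristic map by a polynomial approximation of bounded degree in a chart. Correct it along the boundary of the simplex with a fixed semialgebraic extension operator, so that it agrees with the faces already chosen. The derivative bounds make the $C^1$-error uniformly as small as we like. Such a perturbation of a triangulation is again a triangulation \cite[Theorem 8.8]{Mu}.

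Now $\gamma$ meets each simplex in $\lesssim\ell$ arcs from a fixed definable family.

\subsection*{The shells}
In a tube $T$ of radius $R$, put $\rho=R-\ell/4-1$ if this number is at least $1$. Otherwise let $\rho>0$ be smaller than the distance from $\gamma$ to the core. We call $\{\rho\le r\le R\}$ the \emph{shell} and $\{r\le\rho\}$ the \emph{inner tube}.

An arc that reaches an inner tube has length greater than $\ell/2$. So there is at most one such arc in all of $M$. Adjusting $\rho$ slightly, we may assume that the level $\rho$ is irrational for it.

Cut each arc at its lowest point into two strands. We claim that, in lattice coordinates, the projection of the part of a strand in the shell has length $\lesssim\ell e^{\ell/4}$. In the first case for $\rho$, radial projection from the shell to $\partial T$ expands lengths by $\lesssim e^{R-\rho}\lesssim e^{\ell/4}$. In the second case $e^R\lesssim e^{\ell/4}$, while along a strand $z$ varies by at most $\ell$ and $\theta$ by at most $\pi/2$.

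So we can slice the shells along levels into $\lesssim\ell^2e^{\ell/4}$ layers, in each of which every strand moves by at most one in lattice coordinates. Divide each layer into prisms over the triangles of $\partial Z$, transported to $\partial T$ by the stretching map.

These triangles have bounded diameter in lattice coordinates. So only boundedly many lifts of each strand meet a given lifted prism. By the formulas in Lemma \ref{lem:track}, $\gamma$ meets each prism in $\lesssim\ell$ arcs from a fixed definable family.

Apply Lemma \ref{lem:tangle} to the union of $U$ and the shells. We get a triangulation with $\poly(\ell)\,e^{\ell/4}$ tetrahedra that contains $\gamma$, up to isotopy, as a subcomplex. On the boundary of each inner tube it is linear with $\poly(\ell)$ triangles.

\subsection*{The inner tubes}
Discard the inner tubes that miss $\gamma$. If one remains, it contains a single arc. By Lemma \ref{lem:track}(2), the track of this arc has length $\lesssim e^{\ell/2}$ in lattice coordinates. By Proposition \ref{pro:two strands}, after removing a link we can extend the triangulation over this inner tube with $\lesssim e^{\ell/3}+\poly(\ell)$ further tetrahedra.

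Subdivide barycentrically twice and remove a regular neighborhood of $\gamma$. We obtain a manifold $Y$ bounded by $\Sigma$ and tori. Its triangulation is bounded on $\Sigma$ and has
\[
N\lesssim e^{\ell/3}+\poly(\ell)\,e^{\ell/4}\lesssim e^{\ell/3}
\]
tetrahedra. The union of $Y$ and the closure of $Z-U$ is the complement of a link in $M-\gamma$. By Proposition \ref{pro:surgery} and \eqref{eq:Z},
\[
\vol(M-\gamma)\le\cI(g)+cN\le\vol(M)+c'e^{\ell/3}.
\]
This proves Theorem \ref{thm:upper}.\qed

\begin{rem}\label{rem:extra}
Suppose that the systole of $M$ is at least $s\in(0,1)$. Then $e^R\lesssim1/s$ in every tube. Using the second choice of $\rho$ throughout bounds the gain by $\poly(\ell)/s$.

Theorem \ref{thm:upper} also holds when $M$ has cusps and finite volume. In long Dehn fillings of $M$, the curve $\gamma$ is isotopic to a simple geodesic of nearly the same length, and both volumes converge.
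\end{rem}

\section{Proof of Theorem \ref{thm:lower}}

The manifolds $M_n$ will be Dehn fillings of one cusped manifold $M_\infty$. Constants may depend on $M_\infty$, which is fixed once and for all.

\subsection*{The cusped manifold}
Take a genus two handlebody with boundary $F$, and a non-separating meridian disk with boundary $a$. We use two results of Myers \cite[Theorem 1.1 and Lemma 2.1]{My}. Call a compact Haken manifold \emph{excellent} if it is boundary-irreducible, atoroidal and anannular. First, in a compact connected 3-manifold without boundary spheres, every non-empty proper 1-manifold is homotopic relative to its boundary to one with excellent exterior. Second, gluing excellent manifolds along incompressible boundary subsurfaces of negative Euler characteristic, with incompressible complement in the boundary, gives an excellent manifold.

Cut the handlebody along the disk. Choose two arcs with excellent exterior that run from one copy of the disk to the other and close up to two knots after regluing. The exterior $Q$ of these knots is excellent. It contains an incompressible pair of pants $\Pi$, bounded by $a$ and by a meridian of each knot.

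Let $G$ be the complement in $F$ of an annulus around $a$. Let $M_\infty$ be the interior of the double $Q_1\cup_GQ_2$ of $Q$ along $G$. It is hyperbolic with five cusps, and $G$ is totally geodesic. One cusp corresponds to $a$. Its torus is the union of two annuli $A_1\subset Q_1$ and $A_2\subset Q_2$.

By \cite{Ad}, we may take $\Pi$ embedded and totally geodesic in the interior of $Q_2$. Write $\pi_1(\Pi)=\langle a,b\rangle$, where $b$ and $ba$ are the other two boundary loops. Lift the holonomy to ${\rm SL}_2(\C)$ so that $\tr a=\tr b=2$ and $\tr ba=-2$.

Let $\beta\subset\Pi$ be the simple geodesic from the cusp of $a$ to itself. It lifts to the line from the fixed point of $a$ to the image of that point under $b$. Choose the cusp neighborhood so small that it meets $\beta$ only in two rays.

\subsection*{The geodesics}
Let $a^*$ be a slope on this cusp that meets $a$ once. Let $M_n'$ be the filling of this cusp along $a^*+na$. We use Thurston's hyperbolic Dehn filling theorem, as in \cite{Th,NZ}.

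For large $n$ the manifold $M_n'$ is hyperbolic. It contains a tube $T_n$ that converges geometrically to the cusp neighborhood, and $\pi_1(T_n)$ is generated by $a$. The complex length $l$ of $a$ satisfies $|l|\asymp1/n$. The lattice $\Lambda$ of $T_n$ is generated by $l$ and the complex length of $a^*$, and their ratio converges to the cusp shape. So $\Lambda$ has covolume $\asymp n^{-2}$ and shortest vector of length $\asymp1/n$.

Conjugate so that $a={\rm diag}(e^{l/2},e^{-l/2})$, and let $b_1,b_2$ be the diagonal entries of $b$. The other four cusps are still complete, so
\[
b_1+b_2=2,\qquad b_1e^{l/2}+b_2e^{-l/2}=-2 .
\]
Hence $b_1\sim-4/l$ and $b_2/b_1\to-1$ as $n\to\infty$.

Put $\omega=1+i\pi/2$. Since $\Lambda$ becomes dense in $\C$, there are integers $k=k(n)$ with $kl\to\omega$ modulo $2\pi i$. Let $\xi=e^{kl/2}$, and let $\gamma$ be the closed geodesic of $ba^k$. Then $|\tr ba^k|=|b_1\xi+b_2/\xi|\asymp n$, so
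\[
\ell(\gamma)=2\log n+O(1).
\]

After a diagonal conjugation, the fixed points of $ba^k$ are $e^{\pm w}$. Their sum and product give
\begin{equation}\label{eq:w}
4\cosh^2w=\frac{(b_1\xi-b_2/\xi)^2}{1-b_1b_2}\longrightarrow4\cosh^2(\omega/2).
\end{equation}
So we may assume that $w\to\omega/2$.

The axis of $ba^k$ therefore passes at bounded distance from the axis of $a$. By invariance it also passes at bounded distance from the $b$-translate of that axis. Far from these two lines it is exponentially close to their common perpendicular, which converges to the lift of $\beta$.

It follows that $\gamma$ consists of two arcs. One is an embedded arc that converges smoothly to the part of $\beta$ outside the cusp. The other is a generic arc $\sigma\subset T_n$. The track of $\sigma$ is the graph of $h_\kappa$ over $(0,z_0]$, with $z_0\to1$ and $\kappa\to\coth(1/2)$. All of this remains true with $k+1$ in place of $k$.

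\subsection*{Making them simple}
Fix a large $n$. The structures near the complete one on $M_n'$ are parametrized by the logarithmic holonomies $u=(u_1,\dots,u_4)$ of one peripheral element in each cusp. We choose $b$ and $ba$ for the first two, so that
\[
\tr b=2\cosh(u_1/2),\qquad\tr ba=-2\cosh(u_2/2).
\]
The quantities $l$, $b_1$, $b_2$ and $w$ are holomorphic functions of $u$ near $0$, and the identity in \eqref{eq:w} persists.

A self-intersection of $\sigma$ is an intersection of its lift with a translate by $a^j$. Here $j\ne0$ ranges in a finite set, because $z$ is bounded along the lift. Two lines that meet are coplanar, so the cross-ratio of their endpoints is real. In our case this cross-ratio is
\[
\Phi_j(u)=\frac{\sinh^2(jl/2)}{\sinh^2w}.
\]

We claim that, for one of the exponents $k$ and $k+1$, none of the functions $\Phi_j$ with $j\ne0$ is constant. Suppose not. In the plane $u_3=u_4=0$ there is a complex analytic curve through $0$ on which $l$ is constant. On this curve $\cosh^2w$ is then a non-zero constant for both exponents.

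Divide the two instances of \eqref{eq:w}. Since the two values of $\xi^2$ differ, we find that $b_2/b_1$ is constant on the curve. Using \eqref{eq:w} once more, $b_1$ and $b_2$ are constant. So $\tr b$ and $\tr ba$ are constant, and hence so are $u_1$ and $u_2$. This is a contradiction.

Use the exponent given by the claim. The product $\Psi$ of the finitely many relevant functions ${\rm Im}\,\Phi_j$ is a non-zero real analytic function of $u$. Let $\Psi_0$ be its homogeneous part of lowest degree.

Filling the four cusps along long slopes $(p_i,q_i)$ corresponds to
\[
u_i=\frac{2\pi\sqrt{-1}+o(1)}{p_i+q_i\tau_i},
\]
where the $\tau_i$ are the cusp shapes. Choose non-zero real pairs $(\bar p_i,\bar q_i)$ such that $\Psi_0$ does not vanish at the point with coordinates $2\pi\sqrt{-1}/(\bar p_i+\bar q_i\tau_i)$. Take coprime integers $(p_i,q_i)=t(\bar p_i,\bar q_i)+o(t)$. Then $\Psi(u)\ne0$ for large $t$.

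Let $M_n$ be such a filling, with $t$ so large that the estimates above remain valid. Let $\gamma_n$ be the geodesic of the chosen element. Then $M_n$ is closed, $\gamma_n$ is simple, $\ell(\gamma_n)=2\log n+O(1)$, and $\vol(M_n)<\vol(M_\infty)$.

\subsection*{The volume of the complement}
Topologically $M_n=Q_1'\cup Q_2'\cup T_n$, where $Q_i'$ is a long Dehn filling of $Q_i$ along its two tori. Apply the filling theorem to the double of $Q$ along $F$. It shows that each $Q_i'$ is hyperbolic with totally geodesic boundary, and that the cores of the filling are geodesics in its interior. Outside $T_n$, the curve $\gamma_n$ is isotopic to $\beta\subset Q_2'$, with both endpoints in $A_2$.

Let $H$ be the exterior of $\sigma$ in $T_n$, and let $S=\partial T_n-\sigma$. The core $a$ of $A_1$ is isotopic in $S$ to a straight curve, because this is so in the limit. Propositions \ref{pro:distance} and \ref{pro:volume} show that $D_a$ is hyperbolic and
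\begin{equation}\label{eq:Da}
\vol(D_a)\gtrsim n^{2/3}.
\end{equation}

Let $F^\circ$ be the surface $\partial Q_2'=G\cup A_2$, punctured at the two endpoints of $\beta$. It divides the exterior of $\gamma_n$ into the exterior of $\beta$ in $Q_2'$ and the manifold
\[
X=Q_1'\cup_{A_1}H .
\]
We check that $F^\circ$ is incompressible on both sides.

The double $DX$ of $X$ along $F^\circ$ is the union of $D_a$ and the double of $Q_1'$ along $G$. These are two hyperbolic manifolds, glued along a boundary torus. So $DX$ is irreducible, $F^\circ$ is incompressible in $X$, and $\cV(DX)\ge\vol(D_a)$.

Suppose that $F^\circ$ compresses in $Q_2'-\beta$. Since $\partial Q_2'$ is incompressible, the boundary of the compressing disk bounds a disk in $\partial Q_2'$, which contains an endpoint of $\beta$. The two disks bound a ball, and this ball contains $\beta$. So $\beta$ is homotopic into $\partial Q_2'$ relative to its endpoints, and $b$ is conjugate into $\pi_1(\partial Q_2')$. But $b$ is a non-zero power of a core of the filling, whose geodesic lies in the interior. This is a contradiction.

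Theorem \ref{thm:ast} and \eqref{eq:Da} now give
\[
\vol(M_n-\gamma_n)\ge\tfrac12\cV(DX)\ge\tfrac12\vol(D_a)\gtrsim n^{2/3}.
\]
This proves Theorem \ref{thm:lower}.\qed

\begin{proof}[Proof of Corollary \ref{cor:sharp}]
The upper bound is Theorem \ref{thm:upper}. For large $\ell$, the lower bound follows from Theorem \ref{thm:lower} with $n\asymp e^{\ell/2}$.

For small $\ell$, fill a fixed one-cusped manifold along the slopes $(1,n)$. By Neumann and Zagier \cite{NZ}, the cores have lengths $\lambda_n\asymp n^{-2}$, and drilling them gains $(\pi/2+o(1))\lambda_n$. So $\Delta(\ell)\gtrsim\ell$ for small $\ell$. Intermediate values of $\ell$ are covered by the monotonicity of $\Delta$.
\end{proof}

\end{document}
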